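\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}

\title{Unimodular Hyperbolic Triangulations:\\ Poisson and Martin Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a unimodular random triangulation circle packed in the unit disc.
With no moment assumption on the degrees, we prove that random walk has
positive hyperbolic speed, that it converges to the unit circle, that its
exit measure is non-atomic and fully supported, and that the circle is the
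Poisson boundary. Angel, Hutchcroft, Nachmias and Ray obtained these
conclusions from a second moment assumption.

They also conjectured that the circle is the Martin boundary whenever the
expected degree is finite. We prove that it is the Martin boundary if
$\E[\deg(\rho)\one(\deg(\rho)>d)]=o(1/\log d)$, and we disprove the conjecture
by an example in which this quantity is $O(1/\log d)$.
\end{abstract}

\section{Introduction}

In a \textbf{circle packing} of a planar graph, vertices are represented by
discs with disjoint interiors and edges by tangencies. By the work of He and
Schramm \cite{HS}, an infinite, simple, one-ended planar triangulation can be
packed so as to fill exactly one of the plane and the unit disc $\D$. In the
second case it is called \textbf{CP hyperbolic}, and one would like to read the
behaviour of random walk at infinity from the circle $\partial\D$.

This is possible when the degrees are bounded. Benjamini and Schramm
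\cite{BS} showed that the walk converges to $\partial\D$. Angel, Barlow,
Gurel-Gurevich and Nachmias \cite{ABGN} identified $\partial\D$ with the
Poisson boundary, which describes the bounded harmonic functions, and with the
Martin boundary, which describes the positive ones. These results can fail for
unbounded degrees. Angel, Hutchcroft, Nachmias and Ray
\cite[Theorem 1.3]{AHNR} recovered convergence and the Poisson boundary for
unimodular random triangulations $(G,\rho)$ with $\E[\deg^2(\rho)]<\infty$.
They asked whether this moment assumption can be weakened, and conjectured that
$\E[\deg(\rho)]<\infty$ suffices to identify the Martin boundary
\cite[Problem 8.6 and Conjecture 8.2]{AHNR}.

We call $(G,\rho)$ a \textbf{unimodular hyperbolic triangulation} if it is a
unimodular random rooted planar triangulation that is almost surely simple,
one-ended and CP hyperbolic. We fix a packing of $G=(V,E)$ in $\D$. The disc
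of $v$ has Euclidean centre $z(v)$, Euclidean radius $r(v)$ and hyperbolic
centre $z_h(v)$. Given $G$, the law of simple random walk $(X_n)$ from $v$ is
$P_v$, with expectation $E_v$. Our first theorem removes the moment assumption
altogether, so that the expected degree may be infinite.

\begin{thm}\label{thm:poisson}
Let $(G,\rho)$ be a unimodular hyperbolic triangulation. Almost surely:
\begin{enumerate}
\item $z(X_n)$ and $z_h(X_n)$ converge to a common point $\Xi\in\partial\D$.
\item For each $v$, the law $\nu_v$ of $\Xi$ under $P_v$ is non-atomic and has
support $\partial\D$.
\item Every bounded harmonic function on $G$ has the form
$v\mapsto E_v[\phi(\Xi)]$ for a bounded Borel function $\phi$ on $\partial\D$.
\end{enumerate}
\end{thm}

\paragraph{The Martin boundary.}
Let $g(x,y)=\sum_nP_x(X_n=y)/\deg(y)$ be the Green function. The
\textbf{Martin compactification} $\cM$ is the smallest compactification of $V$
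to which all the functions $K(x,\cdot)=g(x,\cdot)/g(\rho,\cdot)$ extend
continuously. To identify it one must control every point of the circle,
including those in whose direction the triangulation is very atypical.

\begin{thm}\label{thm:martin}
Let $(G,\rho)$ be a unimodular hyperbolic triangulation. Almost surely, $z$
extends to a continuous surjection $\pi:\cM\to z(V)\cup\partial\D$, and all
but countably many points have a single preimage. If
\begin{equation}\label{eq:tail}
\liminf_{d\to\infty}\ (\log d)\,\E\big[\deg(\rho)\one(\deg(\rho)>d)\big]=0,
\end{equation}
then $\pi$ is almost surely a homeomorphism. In this case, for every
$\xi\in\partial\D$, the function $K(\cdot,\pi^{-1}(\xi))$ is minimal harmonic,
and it is the only positive harmonic function that equals $1$ at $\rho$ and is
$O(g(\cdot,\rho))$ outside each neighbourhood of $\xi$.
\end{thm}

Condition \eqref{eq:tail} holds if $\E[\deg(\rho)\log\deg(\rho)]<\infty$. It
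therefore covers the whole setting of \cite[Theorem 1.3]{AHNR}, including the
hyperbolic Poisson--Delaunay triangulations. The conjecture in \cite{AHNR} also
characterises the harmonic function at $\xi$ by boundedness away from $\xi$.
Since constants have that property, we use the bound by $g$ instead.

The zero in \eqref{eq:tail} cannot be relaxed to finiteness. In particular,
the conjecture is false under a first moment assumption.

\begin{thm}\label{thm:example}
There is a unimodular hyperbolic triangulation with
\[
\E\big[\deg(\rho)\one(\deg(\rho)>d)\big]=O(1/\log d)
\]
such that, almost surely, $\pi$ sends two distinct minimal points of the Martin
boundary to the same point of $\partial\D$.
\end{thm}

This example has $\E[\deg(\rho)\log^p\deg(\rho)]<\infty$ for all $p<1$. Our
last result extends the positivity assertion of \cite[Theorem 1.4]{AHNR},
again with no moment assumption.

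\begin{thm}\label{thm:speed}
In every unimodular hyperbolic triangulation, almost surely
\[
\liminf_{n\to\infty}\frac{d_{hyp}(z_h(\rho),z_h(X_n))}{n}
\geq\liminf_{n\to\infty}\frac{-\log r(X_n)}{n}>0.
\]
\end{thm}

\paragraph{Methods and earlier work.}
The second moment enters \cite{AHNR} through the Ring Lemma, which we do not
use. As in \cite{AHNR}, we start from the non-amenable percolation of
Benjamini, Lyons and Schramm \cite{BLS}. We use it to build paths that serve as
barriers for the walk, in a manner related to Gou\"ezel's $\ell^2$ estimates for
barriers in hyperbolic groups \cite{Gou}. Hutchcroft and Peres \cite{HP} showed
that convergence and non-atomicity suffice to identify the Poisson boundary.

The classical route to the Martin boundary is a boundary Harnack inequality
that is uniform over scales \cite{Anc,ABGN}. Our barriers only give a
non-uniform one. To compensate, we attach to each point at which $\pi$ is not
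injective a measured family of level lines, and rule these out by mass
transport. This measure is modelled on geodesic currents \cite{Bon}; see
\cite[Section 11]{MGT} for questions relating currents to Green functions on
surface groups. The counterexample was suggested by the fact that, for finitely
supported walks on relatively hyperbolic groups, a rank one parabolic point
splits into two Martin points \cite{DGGP}.

\paragraph{Organization of the paper.}
Section \ref{sec:background} collects the tools we need.
Theorems \ref{thm:poisson}--\ref{thm:speed} are proved, in order, in Sections
\ref{sec:boundary}--\ref{sec:speed}. Section \ref{sec:problems} lists two
questions that we leave open.

\section{Background and Definitions}\label{sec:background}

\subsection{Unimodularity and circle packing}

A random rooted graph or map, possibly with marks, is \textbf{unimodular} if it
obeys the \textbf{mass transport principle}
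$\E\sum_vF(G,\rho,v)=\E\sum_vF(G,v,\rho)$ for all non-negative Borel functions
$F$ of doubly rooted isomorphism classes. A property that holds almost surely
at the root then holds almost surely at every vertex. Unimodularity is preserved
by conditioning on an event that does not depend on the root, and every
unimodular law is a mixture of ergodic ones \cite{AL}. By
\cite[Theorem 1.1]{AHNR}, a unimodular, simple, one-ended planar triangulation
that is ergodic is CP hyperbolic if and only if $\E[\deg(\rho)]>6$.

Joining the Euclidean centres of tangent discs gives a locally finite
triangulation of $\D$. Since $\sum_vr(v)^2\le1$, only finitely many of its
triangles exceed any given diameter. Thus $z(V)$ accumulates at every point of
$\partial\D$, and $z$ and $z_h$ have the same boundary limits. We identify $v$
with $z(v)$ when speaking of limits and neighbourhoods in $\overline\D$. The
Jordan curve theorem gives the following \textbf{crossing property}. Suppose
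that two paths from a common vertex converge to $\eta,\eta'\in\partial\D$, and
that $\zeta,\zeta'$ lie in different components of
$\partial\D\setminus\{\eta,\eta'\}$. Then every curve in $\D$ joining
sufficiently small neighbourhoods of $\zeta$ and $\zeta'$ meets one of the two
paths.

The packing is unique up to M\"obius maps preserving $\D$ \cite{Sch}. Call an
object \textbf{canonical} if it is a Borel function of the packed, possibly
marked, triangulation that does not depend on the root and is equivariant under
these maps. Canonical objects may be used to define mass transports. The next
lemma isolates two arguments from \cite[Section 5.2]{AHNR}. We give the proof to
show that no moments are needed.

\begin{lemma}\label{lem:closed}
In a marked unimodular hyperbolic triangulation, a canonical closed set
$\Lambda\subseteq\partial\D$ is almost surely either empty or all of
$\partial\D$.
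\end{lemma}

\begin{proof}
Suppose that $\Lambda$ is a single point with positive probability, and
condition on this event. Map the packing to the upper half-plane with this point
at $\infty$. The angles of the straight line drawing are then canonical. Let
each vertex send each of its angles to all three vertices of the corresponding
face. The mass transport principle gives $6=\E[\deg(\rho)]$, a contradiction.

Suppose next that $\Lambda\ne\partial\D$ has at least two points. Each
complementary arc bounds a hyperbolic half-plane, and these half-planes are
disjoint. If $z_h(v)$ lies in one of them, project it orthogonally to the
bounding geodesic, and let $v$ share a unit mass among the vertices whose
hyperbolic centres are nearest to the projection. The infinitely many vertices
near an interior point of an arc project into a compact segment. Hence some
vertex receives infinite mass, and this has probability zero.
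\end{proof}

\subsection{Potential theory}

Let $G$ be transient. The Green function is symmetric, and a non-negative
superharmonic function $h$ satisfies
\begin{equation}\label{eq:harnack}
h(x)\ge\frac{h(y)}{\deg(x)}\quad\text{for }x\sim y,
\qquad
h(x)\ge P_x(\text{hit }\rho)\,h(\rho)=\frac{g(x,\rho)}{g(\rho,\rho)}h(\rho).
\end{equation}
We use the following \textbf{maximum principle}. If $u$ is subharmonic on
$S\subseteq V$, is at most $Cg(\cdot,p)$ on $S$, and is non-positive on the
outer vertex boundary of $S$, then $u\le0$ on $S$. Indeed, $u^+\one_S$ is
subharmonic on $V$ and $E_v[g(X_n,p)]\to0$. It follows that, for $t>0$, every
component of either of the sets
\begin{equation}\label{eq:levelsets}
\{v:g(v,p)>t\},\qquad\{v:g(v,p)>t\,g(v,q)\}
\end{equation}
contains $p$. In particular these sets are connected.

We recall the basic facts of Martin theory \cite[Section 24]{Woe}. Distinct
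points $\alpha\in\partial\cM$ give distinct positive harmonic functions
$h_\alpha=K(\cdot,\alpha)$. The point $\alpha$ is \textbf{minimal} if every
positive harmonic function below $h_\alpha$ is a multiple of it. Each positive
harmonic $h$ equals $\int h_\alpha\,d\mu_h(\alpha)$ for a unique measure $\mu_h$
on the minimal points. The \textbf{$h$-process} steps from $x$ to a neighbour
$y$ with probability $h(y)/(h(x)\deg(x))$. Started from $\rho$, it converges in
$\cM$ to a point with law $\mu_h/h(\rho)$, and given that this point is $\alpha$
it is an $h_\alpha$-process. In particular, every minimal point is the limit of
a path from $\rho$. We write
\[
N_\alpha(x)=h_\alpha(x)/g(x,\rho)
\]
for the Na\"{\i}m kernel. By \eqref{eq:harnack}, $N_\alpha\ge1/g(\rho,\rho)$.

\begin{lemma}\label{lem:blowup}
Along an $h$-process, $h(X_n)/g(X_n,\rho)\to\infty$ almost surely. For every
$\alpha\in\partial\cM$, we have $N_\alpha(x)\to\infty$ as $x\to\alpha$ in $\cM$.
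\end{lemma}

\begin{proof}
For the $h$-process from $\rho$, the ratio $g(X_n,\rho)/h(X_n)$ is a positive
supermartingale whose mean $E_\rho[g(X_n,\rho)]/h(\rho)$ tends to zero. This
gives the first claim.

Let $h=h_\alpha$ and let $S\ni\rho$ be finite. For $w\in S$, let $m(w)$ be
$\deg(w)h(w)$ times the probability that the $h$-process from $w$ never returns
to $S$. The $h$-process from $x$ makes its last visit to $S$ at $w$ with
probability $g(x,w)m(w)/h(x)$. Hence $h(x)\ge\sum_wg(x,w)m(w)$, and
\[
\liminf_{x\to\alpha}N_\alpha(x)\ge\sum_{w\in S}h(w)m(w)
=\sum_{w\in S}g(\rho,w)m(w)N_\alpha(w).
\]
The right side is the mean of $N_\alpha$ at the last visit to $S$ of the
$h$-process from $\rho$. By the first claim and Fatou's lemma, it tends to
infinity as $S\uparrow V$.
\end{proof}

\section{Boundary Theory without Moments}\label{sec:boundary}

\subsection{Barriers and convergence to the boundary}

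\begin{prop}\label{prop:barriers}
A unimodular hyperbolic triangulation is almost surely transient and contains
paths $\gamma_1,\gamma_2,\dots$ from $\rho$ that converge to a dense set of
points of $\partial\D$ and satisfy
\begin{equation}\label{eq:barriers}
\sum_{v\in\gamma_i}\sum_{w\in\gamma_j}\deg(v)\deg(w)g(v,w)<\infty
\qquad\text{for all }i\ne j.
\end{equation}
\end{prop}

\begin{proof}
We may assume ergodicity. We first run the construction of \cite{BLS}, as in
\cite[Theorem 3.2]{AHNR}, where the expected degree is assumed finite. Let
$\omega_0$ be the subgraph induced by the vertices of degree at most $\Delta$.
Vertices outside a subgraph are given degree zero in it. Choose $\Delta$ and
$\delta>0$ with $\E[\deg_{\omega_0}(\rho)]>6+2\delta$. Given $\omega_n$, take
an independent Bernoulli$(1/2)$ site percolation on it. Obtain $\omega_{n+1}$ by
deleting each finite cluster $S$ that has fewer than $\delta|S|$ boundary edges
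in $\omega_n$.

By planarity, deleting $S$ removes at most $(3+\delta)|S|$ edges. Let both
endpoints of each such edge spread a unit mass uniformly over $S$. Then
\[
\E[\deg_{\omega_n}(\rho)-\deg_{\omega_{n+1}}(\rho)]
\le(6+2\delta)\,\P(\rho\in\omega_n\setminus\omega_{n+1}).
\]
Summing over $n$ shows that $\omega=\bigcap\omega_n$ is non-empty with positive
probability. By ergodicity this remains true conditionally on almost every $G$.
Every finite connected $S\subset\omega$ has at least $\delta|S|$ boundary edges
in $\omega$, since otherwise it would have a fixed positive chance of deletion
at every late step. Thus $\omega$ is non-amenable, and its vertices have degree
at most $\Delta$ in $G$.

By Cheeger's inequality \cite[Chapter 6]{LP}, random walk $(Y_n)$ on $\omega$
has spectral radius less than one. Also, the Dirichlet energy in $G$ of a
finitely supported function satisfies
$\mathcal E(f)\ge c\sum_{v\in\omega}f(v)^2$ for some $c>0$. For $\mu$ finitely
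supported in $\omega$ we obtain
\[
\langle\mu,g\mu\rangle=\sup_f\big(2\langle\mu,f\rangle-\mathcal E(f)\big)
\le c^{-1}\|\mu\|_2^2 .
\]
So $G$ is transient and $g$ is a bounded operator on $\ell^2(\omega)$.

The $\ell^2$ norm of the law of $Y_n$ decays exponentially. Hence the expected
occupation measure $\mu_y$ of $Y$ started at $y$ belongs to $\ell^2(\omega)$.
The sum $\sum_nr(Y_n)$ has mean $\langle\mu_y,r\rangle<\infty$, so $Y$ converges
to a point of $\partial\D$. For independent walks $Y,Y'$ from $y,y'$, the sum
$\sum_{m,n}g(Y_m,Y'_n)$ has mean $\langle\mu_y,g\mu_{y'}\rangle<\infty$.

The closure of the union over $y\in\omega$ of the supports of the laws of
$\lim Y_n$ is canonical. By Lemma \ref{lem:closed} it is $\partial\D$ when
$\omega\neq\emptyset$. For each arc in a countable base of $\partial\D$, we can
therefore sample a walk on $\omega$ conditioned on an event of positive
probability that it converges inside the arc. Do this independently for the
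different arcs, and join the starting points to $\rho$ by finite paths. The
added vertices do not affect the finiteness in \eqref{eq:barriers}, by
\eqref{eq:harnack}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}, item 1]
The terms with $v=\rho$ in \eqref{eq:barriers} show that the walk visits each
$\gamma_j$ finitely often. By transience it accumulates only on $\partial\D$. If
it had two accumulation points, the crossing property would force infinitely
many visits to some $\gamma_i\cup\gamma_j$.
\end{proof}

\subsection{The exit measure and the Poisson boundary}

When the expected degree is infinite, biasing by the degree no longer gives a
stationary probability measure. The following bound takes its place. Write
$|\nu_u\wedge\nu_v|$ for the total mass of the minimum of the two measures.

\begin{lemma}\label{lem:overlap}
$\E\sum_{v\sim\rho}|\nu_\rho\wedge\nu_v|\le12$.
\end{lemma}

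\begin{proof}
Let $S_{uv}$ be the set of $\xi\in\partial\D$ such that, in the half-plane
packing with $\xi$ at $\infty$, the Euclidean radius of $v$ is at least that of
$u$. Send mass $(\nu_u\wedge\nu_v)(S_{uv})$ from $u$ to each neighbour $v$. A
disc in a packing touches at most six discs that are at least as large as
itself, so $u$ sends at most $6$ in total. Since
$S_{uv}\cup S_{vu}=\partial\D$, the sum in the lemma is at most the mass sent by
$\rho$ plus the mass received by $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}, items 2 and 3]
The measures $\nu_v$ are mutually absolutely continuous. Their common support is
canonical, so it is $\partial\D$ by Lemma \ref{lem:closed}.

Let $\xi(v)$ be the atom of $\nu_v$ of mass greater than $1/2$, if there is one.
Let $H$ be the set of edges $uv$ for which $\xi(u)$ and $\xi(v)$ exist and are
equal. Lemma \ref{lem:overlap} gives $\E[\deg_H(\rho)]\le24$. Let $q(v)$ be the
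probability that the walk from $v$ only ever uses edges of $H$. Then
$\deg(v)q(v)=\sum_{u:uv\in H}q(u)$, so mass transport gives
\[
\E[\deg(\rho)q(\rho)]=\E[\deg_H(\rho)q(\rho)]<\infty.
\]
Hence every vertex with $q>0$ has all its edges in $H$, and its neighbours also
have $q>0$.

If the exit measure has an atom $\xi$, then $\nu_{X_n}(\{\xi\})\to1$ on the event
$\Xi=\xi$, by L\'evy's 0-1 law. Thus $q>0$ at some vertex, so $H=E$ and $\xi(v)$
does not depend on $v$. This is a canonical point of $\partial\D$, contrary to
Lemma \ref{lem:closed}. This proves item 2.

By \cite[Theorem 1.3]{HP}, item 3 holds for any planar graph embedded in $\D$ on
which the walk converges to $\partial\D$ with a non-atomic limit.
\end{proof}

\section{The Martin Boundary}\label{sec:martin}

The first three subsections are deterministic. They use only the conclusions of
Proposition \ref{prop:barriers} and Theorem \ref{thm:poisson}.

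\subsection{A boundary Harnack inequality}

\begin{lemma}\label{lem:carleson}
If $A,B\subset V$ have disjoint closures in $\overline\D$, then $K$ is bounded
on $A\times B$.
\end{lemma}

\begin{proof}
Suppose that $K(x_n,a_n)\to\infty$ with $x_n\in A$ and $a_n\in B$. By
\eqref{eq:harnack} and the inequality $g(x,a)\le g(a,a)$, both sequences leave
every finite set. We may assume that they converge to distinct points
$\zeta,\zeta'\in\partial\D$. By \eqref{eq:levelsets} there is a path $\sigma_n$
from $x_n$ to $a_n$ on which $g(\cdot,a_n)>g(x_n,a_n)/2$. Optional stopping gives
$P_\rho(\text{hit }\sigma_n)\le2/K(x_n,a_n)\to0$. However, by full support, the
limits of two independent walks from $\rho$ separate $\zeta$ from $\zeta'$ with
positive probability. On this event, for every large $n$, one of the walks hits
$\sigma_n$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:bhp}
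The map $z$ extends to a continuous surjection $\pi:\cM\to z(V)\cup\partial\D$.
For each $\xi\in\partial\D$, the fibre $F_\xi=\pi^{-1}(\xi)$ has the following
properties.
\begin{enumerate}
\item Outside any neighbourhood of $\xi$, the functions $N_\alpha$ with
$\alpha\in F_\xi$ are uniformly bounded.
\item Each of these functions extends continuously to $\cM\setminus F_\xi$.
\item If $h$ is positive and harmonic, and is $O(g(\cdot,\rho))$ outside every
neighbourhood of $\xi$, then $\mu_h$ is carried by $F_\xi$. This applies in
particular to $h_\alpha$ for $\alpha\in F_\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\eta\in\partial\D\setminus\{\xi\}$. Let $\Gamma$ be the union of two of the
paths $\gamma_i$ whose endpoints separate $\xi$ from $\eta$. Let $\Gamma'$ be the
union of two others whose endpoints separate $\xi$ from both endpoints of
$\Gamma$. Take small neighbourhoods $U$ of $\xi$ and $U'$ of $\eta$. For all but
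finitely many $w\in\Gamma$, every path from $U$ to $w$ meets $\Gamma'$. For these
$w$ and all $a\in U$, Lemma \ref{lem:carleson} gives
\[
g(a,w)\le\sum_{v\in\Gamma'}\deg(v)g(a,v)g(v,w)
\le Cg(a,\rho)\sum_{v\in\Gamma'}\deg(v)g(v,w).
\]
By \eqref{eq:harnack}, the final bound holds for all $w\in\Gamma$ after
increasing $C$. Set
\[
m_a(w)=\frac{P_a(\text{the first visit to $\Gamma$ is at }w)}{g(a,\rho)}
\le\frac{\deg(w)g(a,w)}{g(a,\rho)}.
\]
By \eqref{eq:barriers}, the functions $m_a$ with $a\in U$ are dominated by a
single summable function on $\Gamma$. Every path from $U$ to $U'$ meets $\Gamma$,
so
\[
\frac{K(x,a)}{g(x,\rho)}=\sum_{w\in\Gamma}m_a(w)K(w,x)
\qquad(a\in U,\ x\in U').
\]

Say that $\alpha\in\partial\cM$ lies over $\xi$ if some sequence of vertices
tends to $\alpha$ in $\cM$ and to $\xi$ in $\overline\D$. Along a subsequence,
$m_a$ converges pointwise to some $m$, and dominated convergence gives
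\begin{equation}\label{eq:naim}
N_\alpha(x)=\sum_{w\in\Gamma}m(w)K(w,x)\qquad(x\in U').
\end{equation}
By Lemma \ref{lem:carleson}, $K$ is bounded on $\Gamma\times U'$. Thus the
functions $N_\alpha$ with $\alpha$ over $\xi$ are uniformly bounded on $U'$. By
compactness and \eqref{eq:harnack}, they are uniformly bounded outside any
neighbourhood of $\xi$.

If $\alpha$ lay over two points, we would have $h_\alpha\le Cg(\cdot,\rho)$
everywhere, contrary to the maximum principle. So each $\alpha$ lies over exactly
one point $\pi(\alpha)$. By compactness this extension of $z$ is continuous and
onto, and item 1 is proved. Item 2 holds because the functions $K(w,\cdot)$ are
continuous and the series \eqref{eq:naim} converges uniformly. Under the
hypothesis of item 3, Lemma \ref{lem:blowup} forces the $h$-process to converge
to $\xi$, so its limit in $\cM$ belongs to $F_\xi$.
\end{proof}

In particular, every fibre contains a minimal point, and a fibre with more than
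one point contains at least two minimal points.

\subsection{There are countably many exceptional points}

For vertices $x,y$ and $\alpha\in\partial\cM$, let
$\psi_{xy}(\alpha)=h_\alpha(x)/h_\alpha(y)$.

\begin{lemma}\label{lem:alternate}
If $\alpha_1,\dots,\alpha_4$ lie over four distinct points in cyclic order, then
\[
\min\{\psi_{xy}(\alpha_1),\psi_{xy}(\alpha_3)\}
\le\max\{\psi_{xy}(\alpha_2),\psi_{xy}(\alpha_4)\}.
\]
\end{lemma}

\begin{proof}
Otherwise choose $t$ strictly between the two sides. By Proposition
\ref{prop:bhp}(3), we may replace each $\alpha_i$ by a minimal point of the same
fibre without changing the sign of $h_{\alpha_i}(x)-th_{\alpha_i}(y)$. Each
$\alpha_i$ is now the limit of a path. The first and third paths eventually stay
in $\{g(x,\cdot)>tg(y,\cdot)\}$, and the other two in
$\{g(x,\cdot)<tg(y,\cdot)\}$. These sets are disjoint, and they are connected by
\eqref{eq:levelsets}. This contradicts the crossing property.
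\end{proof}

Let $x\sim y$, so that $1/\deg(x)\le\psi_{xy}\le\deg(y)$. If
$\alpha_1,\dots,\alpha_n$ lie over distinct points in cyclic order, the lemma
shows that the cyclic sequence $\psi_{xy}(\alpha_i)$ crosses almost every level
at most twice. Integrating over levels,
\[
\sum_i|\log\psi_{xy}(\alpha_{i+1})-\log\psi_{xy}(\alpha_i)|
\le2\log(\deg(x)\deg(y)).
\]
Hence $\psi_{xy}(\alpha)$ converges as $\pi(\alpha)$ tends to $\xi$ strictly from
one side. The ratios along edges determine $h_\alpha$, so $\alpha$ itself
converges. We denote the limits from the counterclockwise and clockwise sides by
$\xi^+,\xi^-\in F_\xi$, and put
\[
f_\xi=\log(h_{\xi^+}/h_{\xi^-})=\log(N_{\xi^+}/N_{\xi^-}).
\]
This function extends continuously to $\cM\setminus F_\xi$. The variation bound
gives
\begin{equation}\label{eq:jumps}
\sum_{\xi\in\partial\D}|f_\xi(x)-f_\xi(y)|\le2\log(\deg(x)\deg(y))
\qquad(x\sim y).
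\end{equation}
Call $\xi$ \textbf{exceptional} if $\xi^+\ne\xi^-$, or equivalently if $f_\xi$ is
not constant. By \eqref{eq:jumps} there are at most countably many exceptional
points. By continuity, Lemma \ref{lem:alternate} may be applied to $\xi^-$ and
$\xi^+$ as though they lay just before and just after $\xi$.

\begin{lemma}\label{lem:single}
If $\xi$ is not exceptional, then $F_\xi$ is a single point.
\end{lemma}

\begin{proof}
Write $h=h_{\xi^\pm}$, and suppose that $h_\alpha\ne h$ for some
$\alpha\in F_\xi$. Let $s=\inf_Vh_\alpha/h$. The harmonic function $h_\alpha-sh$
is non-negative and not identically zero, so it is at least $cg(\cdot,\rho)$ for
some $c>0$. Fix $\beta\in\partial\cM\setminus F_\xi$. Near $\beta$ we have
$h\le Cg(\cdot,\rho)$, and hence $h_\alpha/h\ge s+c/C$. Choose $y$ with
$h_\alpha(y)/h(y)<s+c/C$. For $x$ near $\beta$ we then have
$\psi_{xy}(\alpha)>\psi_{xy}(\xi^\pm)$. By Lemma \ref{lem:blowup},
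$h_\beta(x)/h(x)\to\infty$ as $x\to\beta$, so we can also arrange that
$\psi_{xy}(\beta)>\psi_{xy}(\xi^\pm)$. The points $\alpha,\xi^+,\beta,\xi^-$
violate Lemma \ref{lem:alternate}.
\end{proof}

This proves the first assertion of Theorem \ref{thm:martin}.

\subsection{Level lines at an exceptional point}

Fix an exceptional point $\xi$ and write $f=f_\xi$.

\begin{lemma}\label{lem:range}
For every vertex $y$ there are minimal points $\beta,\beta'\notin F_\xi$ with
$f(\beta')\le f(y)\le f(\beta)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to find $\beta$. Fix
$\beta_0\in\partial\cM\setminus F_\xi$, and let $\beta$ be minimal with
$\pi(\beta)$ on the counterclockwise side of $\xi$. As $\pi(\beta)\to\xi$ we have
$\beta\to\xi^+$, so $N_{\xi^+}(\beta)\to\infty$ by Lemma \ref{lem:blowup}, while
$N_{\beta_0}(\beta)$ stays bounded. We can thus fix $\beta$ so that
$\xi^-,\xi^+,\beta,\beta_0$ are in cyclic order and
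\[
N_{\xi^+}(\beta)/h_{\xi^+}(y)>N_{\beta_0}(\beta)/h_{\beta_0}(y).
\]
For $x$ close enough to $\beta$, this inequality and Lemma \ref{lem:blowup} give
\[
\psi_{xy}(\beta)>\psi_{xy}(\xi^+)>\psi_{xy}(\beta_0).
\]
If $f(\beta)<f(y)$, we can also take $f(x)<f(y)$, which says that
$\psi_{xy}(\xi^-)>\psi_{xy}(\xi^+)$. This violates Lemma \ref{lem:alternate}.
\end{proof}

Let $t\notin f(V)$. Call an edge \textbf{cut} if $f-t$ has opposite signs at its
endpoints. Each face has zero or two cut edges. Joining their midpoints across
each face produces disjoint simple curves, the \textbf{level lines} at level $t$.
A level line is \textbf{transversal} if one of its ends converges to $\xi$ and
the other converges to a different point of $\partial\D$.

\begin{lemma}\label{lem:lines}
For all but countably many $t\in(\inf_Vf,\sup_Vf)$ there is a transversal line at
level $t$.
\end{lemma}

\begin{proof}
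Choose countably many minimal points $\beta_i\notin F_\xi$ with dense images in
$\partial\D$, and paths from $\rho$ converging to them. Exclude the levels in
$f(V)$ and the levels $f(\beta_i)$.

Every component of $\{f>t\}$ or $\{f<t\}$ accumulates at $\xi$. Otherwise
Proposition \ref{prop:bhp}(1) would let us apply the maximum principle to
$\pm(h_{\xi^+}-e^th_{\xi^-})$ on that component. Each side of a level line
contains such a component, so all level lines are bi-infinite. The path to
$\beta_i$ contains only finitely many cut edges, since $f$ tends to
$f(\beta_i)\neq t$ along it. By the crossing property, each end of each level
line therefore converges. Both sides of a line accumulate at $\xi$, so $\xi$ is
one of its endpoints.

By Lemma \ref{lem:range}, there is a bi-infinite path whose ends converge to
points $\beta',\beta\notin F_\xi$ with $f(\beta')<t<f(\beta)$. It traverses cut
edges a finite, odd number of times, so it crosses some level line $L$ an odd
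number of times. If both ends of $L$ converged to $\xi$, then both ends of the
path would lie outside the Jordan curve $L\cup\{\xi\}$, and the number of
crossings would be even. So $L$ is transversal.
\end{proof}

\subsection{Ruling out exceptional points}

\begin{proof}[Proof of Theorem \ref{thm:martin}]
Assume \eqref{eq:tail}. We show that almost surely no point is exceptional. By
Lemma \ref{lem:single}, $\pi$ is then a continuous bijection of compact metric
spaces, and the remaining assertions follow from Proposition \ref{prop:bhp}.

Regard a transversal line of $f_\xi$ as the sequence of edges that it crosses,
oriented towards $\xi$. Define a measure on such sequences by
\[
\lambda(\mathcal A)=\sum_{\xi\text{ exceptional}}\int
\#\{L\in\mathcal A:L\text{ is a transversal line of $f_\xi$ at level }t\}\,dt.
\]
The exceptional points form a Borel set with countable sections, so they can be
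enumerated measurably by the Lusin--Novikov theorem. Moving the root only adds a
constant to each $f_\xi$. Hence $\lambda$ is canonical. By Lemma \ref{lem:lines}
it suffices to prove that $\lambda=0$ almost surely.

We first select one edge of each line. Let $L$ run from $\eta$ to $\xi$, and map
the packing to the upper half-plane with $\eta$ at $0$ and $\xi$ at $\infty$.
This picture is unique up to dilation. For $e\in L$, let $A(e)$ be the set of
vertices whose hyperbolic centre has modulus at most that of the left endpoint
of $e$. Define
\[
\Phi(e)=\sup_{\alpha,\alpha'\in F_\xi}\ \sup_{u,v\in A(e)}
\frac{h_\alpha(u)h_{\alpha'}(v)}{h_\alpha(v)h_{\alpha'}(u)}.
\]
This is canonical. It is finite by Proposition \ref{prop:bhp}(1) and the bound
$N_\alpha\ge1/g(\rho,\rho)$. The fibre $F_\xi$ contains two distinct minimal
points, and the ratio of their harmonic functions is unbounded. The sets $A(e)$
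exhaust $V$ as $e$ tends to $\xi$ along $L$, so $\Phi(e)\to\infty$. There is
therefore a last edge of $L$ at which $\lceil\Phi\rceil$ attains its minimum. We
call it the \textbf{anchor} of $L$.

Fix $d$, and call an edge \textbf{light} if both endpoints have degree at most
$d$. By \eqref{eq:jumps},
\begin{equation}\label{eq:capacity}
\lambda(\{L:e\in L\})\le4\log d\qquad\text{for every light edge }e.
\end{equation}
We use two mass transports, each described for one line and then integrated
against $\lambda$. An edge of a line sends and receives mass through its left
endpoint.

In the first transport, each light edge of $L$ sends a unit mass to the anchor.
By \eqref{eq:capacity} each vertex sends at most $4d\log d$. So almost surely
every vertex receives finite mass, and $\lambda$-almost every line has only
finitely many light edges.

If the anchor of such a line is light, then the line has a last light edge $e$.
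The next edge shares a face with $e$ and is not light, so the vertex $w$ opposite
$e$ in this face has degree greater than $d$. In the second transport, the anchor
sends a unit mass to $w$. There are $\deg(w)$ edges opposite $w$, so
\eqref{eq:capacity} and the mass transport principle give
\begin{multline*}
\E\big[\lambda(\text{the anchor is light and has left endpoint }\rho)\big]\\
\le4(\log d)\,\E\big[\deg(\rho)\one(\deg(\rho)>d)\big].
\end{multline*}
The left side increases with $d$, and the right side has lower limit zero. Hence
the lines anchored at $\rho$ almost surely have measure zero. The same then holds
at every vertex, and $\lambda=0$.
\end{proof}

\section{Sharpness of the Tail Condition}\label{sec:example}

\subsection{Triangulations with large degrees}

Consider a triangulation of the plane in which all degrees are even and at least
$12$. Given a simple cycle, let $\tau(v)$ count the triangles at $v$ that lie
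inside it. Euler's formula gives
\begin{equation}\label{eq:GB}
\sum_{v\text{ on the cycle}}(\tau(v)-3)=-6-\sum_{v\text{ inside}}(\deg(v)-6)\le-6.
\end{equation}
In particular, every simple cycle has at least three vertices with $\tau\le2$,
and the triangulation is simple. The \textbf{straight line} $\ell(uv)$ is
obtained by extending the edge $uv$ in both directions, always leaving a vertex
by the edge opposite to the one by which we entered. By \eqref{eq:GB} it is a
simple bi-infinite path without chords.

\begin{lemma}\label{lem:local}
There are integers $D\ge12$ and $\kappa\ge1$ with the following property. Suppose
that all degrees are even and at least $D$, that $xuv$ is a face, and that $p$ is
not in the open side of $\ell(uv)$ containing $x$. Then
\[
g(x,p)\le\frac{\kappa}{\deg(x)}\max\{g(u,p),g(v,p)\}.
\]
\end{lemma}

\begin{proof}
A finite set $S$ spans at most $3|S|$ edges, so it has at least
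$\frac12\sum_{w\in S}\deg(w)$ boundary edges. The spectral radius is therefore at
most an absolute constant $\theta<1$, and $P_y(X_k=y')/\deg(y')\le\theta^k$ for
all $y,y',k$. The expected number of visits to $x$ is at most $1/(1-\theta)$.

Let $u=w_0,w_1,\dots$ be the half of $\ell=\ell(uv)$ that does not contain $v$,
and put $s_j=\sum_{l<j}(\deg(w_l)/2-4)$. By \eqref{eq:GB}, $x$ is not adjacent to
$w_j$ for $j\ge1$. Suppose that a path of length $k$ avoiding $\ell\cup\{x\}$
joins a neighbour $y$ of $x$ to a neighbour $y'$ of $w_j$. Erase its loops and
close it up through $w_j,\dots,w_0,x$. The resulting cycle encloses a disc on the
side of $\ell$ containing $x$. The numbers $i=\tau(x)$ and $i'=\tau(w_j)$
determine $y$ and $y'$, and $\tau(w_l)\ge\deg(w_l)/2-1$ for $l<j$. Thus
\eqref{eq:GB} gives
\[
2(k+1)\ge i+i'+s_j.
\]
Decomposing at the last visit to $x$ before the walk hits $\ell$, we obtain
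\begin{align*}
P_x(\text{first visit $\ell$ at }w_j)
&\le\frac{1}{(1-\theta)\deg(x)}\Big(\one(j=0)
+\sum_{i,i'\ge1}\ \sum_{2(k+1)\ge i+i'+s_j}\theta^k\Big)\\
&\le\frac{C\theta^{s_j/2}}{\deg(x)}
\end{align*}
for an absolute constant $C$. By \eqref{eq:harnack},
$g(w_j,p)\le g(u,p)\prod_{l<j}\deg(w_l)$. Choose $D$ so that
$d\,\theta^{d/4-2}\le1/2$ for all $d\ge D$. Then
\[
\sum_{j\geq0}P_x(\text{first visit $\ell$ at }w_j)\,g(w_j,p)
\le\frac{2C}{\deg(x)}\,g(u,p).
\]
The other half of $\ell$ is treated in the same way. The walk cannot reach $p$
without hitting $\ell$, so adding the two bounds proves the lemma.
\end{proof}

\subsection{Construction}

Let $D_0\ge\max\{D,2\kappa^2\}$ be a multiple of $42$, and let
$D_{n+1}=\kappa D_n^2$. Thus $\kappa D_n=(\kappa D_0)^{2^n}$.

A \textbf{cell} is a pentagon with vertices $A,a,c,b,B$ in cyclic order, divided
into the triangles $Aac$, $AcB$ and $Bcb$. Its \textbf{top edge} is $(A,B)$ and
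its \textbf{bottom edges} are $(a,c)$ and $(c,b)$, all ordered from left to right.
The cell \textbf{owns} the vertices $a,c,b$. Each cell has a height $n\ge0$, and
its own vertices are labelled
\[
d(a)=d(b)=D_n,\qquad d(c)=D_n^2.
\]
If $n\ge1$, each bottom edge is glued to the top edge of a cell of height $n-1$,
respecting the order.

Take a cell of height $N$ with all its descendants, choose a uniform owned vertex
as the root, and let $N\to\infty$. The local limit $(P,o)$ is a unimodular
labelled complex in which every cell has a parent. The owner of $o$ has height
$n$ with probability $2^{-n-1}$. Topologically $P$ is a closed half-plane, and
its boundary is a bi-infinite path through all its vertices. The number
$\tau_P(v)$ of triangles at $v$ is $1$, $3$ or $7$, so
$m(v)=d(v)/(2\tau_P(v))$ is an integer greater than one.

We now reflect $P$ in its boundary edges. Let $W$ be the Coxeter group with an
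involution $s$ for each boundary edge, and the relation $(ss')^{m(v)}=1$ whenever
the edges $s,s'$ meet at $v$. Form $G$ from $W\times P$ by identifying $(w,x)$
with $(ws,x)$ for every point $x$ of the edge $s$. This is the standard reflection
construction; see \cite[Chapter II.12]{BH}. The stabiliser $W_v$ of a vertex
$v\in P$ is dihedral of order $2m(v)$, so $2m(v)$ copies of $P$ close up around
$v$. Hence $G$ is a triangulated surface in which $\deg(v)=d(v)$. It is simply
connected, because $P$ is contractible and the tiling by copies of $P$ is dual to
the Cayley complex of $W$. So $G$ is a triangulation of the plane. It is
one-ended, and it is simple by \eqref{eq:GB}. We orient it by a fair coin.

Bias the law of $(P,o)$ by $1/m(o)$ and put $\rho=o$. To check unimodularity, let
$F$ be a mass transport on $G$, averaged over the two orientations so that it is
$W$-invariant. For $u,v\in P$ put
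\[
\overline F(u,v)=\frac1{|W_u||W_v|}\sum_{w\in W}F(u,wv).
\]
The total masses sent and received by $o$ under $\overline F$ are those under
$F$, divided by $2m(o)$. The mass transport principle for $(P,o)$ thus gives the
one for $(G,\rho)$. All degrees exceed six, so $G$ is CP hyperbolic.

Finally, $d(o)/m(o)\le14$. Therefore
\[
\E\big[\deg(\rho)\one(\deg(\rho)>d)\big]\le C\sum_{n:\,D_n^2>d}2^{-n}=O(1/\log d).
\]

\subsection{Two Martin points over one point of the circle}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We first check that if $uv$ is an interior edge of $P$, then $\ell(uv)$ meets $P$
only in that edge. The line leaves $P$ at both $u$ and $v$, since $\tau_P\le7$.
If it returned, a segment of it and a boundary arc of $P$ would enclose a disc
outside $P$ with $\tau\ge3$ at all but two vertices, contrary to \eqref{eq:GB}.
So the two parts into which $uv$ divides $P$ lie on opposite sides of $\ell(uv)$.

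Fix a bottom edge $(x,y)$ of a cell of height $0$. Let $Q_N$ be its ancestor of
height $N$, with top edge $(A_N,B_N)$, and let $h=g(\cdot,B_N)$. Consider a cell
of height $n$ that is $Q_N$ or one of its descendants. We claim that
\begin{equation}\label{eq:induction}
\frac{h(B)}{h(A)}\ge\frac{D_{n+1}}{\kappa^2}
\quad\Longrightarrow\quad
\min\Big\{\frac{h(c)}{h(a)},\frac{h(b)}{h(c)}\Big\}\ge\frac{D_n}{\kappa^2}.
\end{equation}
Rescale so that $h(B)=1$. The hypothesis becomes $h(A)\le\kappa/D_n^2\le1$.
Lemma \ref{lem:local} for the edge $AB$ gives $h(c)\le\kappa/D_n^2$. For the edge
$Ac$ it then gives $h(a)\le\kappa^2/D_n^3$. Since $c$ and $b$ are adjacent to
$B$, we have $h(c)\ge1/D_n^2$ and $h(b)\ge1/D_n$ by \eqref{eq:harnack}. These
four bounds prove \eqref{eq:induction}.

The hypothesis of \eqref{eq:induction} holds for $Q_N$. Indeed, $h$ is maximal at
$B_N$, so Lemma \ref{lem:local} for the edge $Bc$ of $Q_N$ gives
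$h(A_N)\le\kappa h(B_N)/\deg(A_N)$, and $\deg(A_N)\ge D_{N+1}$. By induction down
the cells, and by the same argument with left and right exchanged,
\[
\frac{g(y,B_N)}{g(x,B_N)}\ge\frac{D_0}{\kappa^2}\ge2
\qquad\text{and}\qquad
\frac{g(y,A_N)}{g(x,A_N)}\le\frac12
\qquad\text{for all }N.
\]
The vertices $A_N$ and $B_N$ leave every finite set, so along a subsequence they
converge to points of $\partial\cM$. These points are distinct by the last
display. Since $A_N$ and $B_N$ are adjacent, $|z(A_N)-z(B_N)|\to0$, and the two
points lie in the same fibre. By Proposition \ref{prop:bhp}(3), this fibre
contains two distinct minimal points.
\end{proof}

\section{Positive Speed}\label{sec:speed}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
We may assume ergodicity. The exit measure is non-atomic, so $\Xi$ is almost
surely not exceptional and determines a Martin kernel $h_\Xi$. We have
$h_\xi(v)=(d\nu_v/d\nu_\rho)(\xi)$ almost everywhere, and given $\Xi$ the walk is
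an $h_\Xi$-process. Thus the ratios $R_n=h_\Xi(X_{n+1})/h_\Xi(X_n)$ satisfy
\begin{equation}\label{eq:ratio}
E_\rho[1/R_n\mid\Xi,X_0,\dots,X_n]=1.
\end{equation}
Let $\Q$ be the law of $(G,(X_n))$ weighted by $\deg(\rho)$. This $\sigma$-finite
measure is shift invariant by the mass transport principle. We claim that, for
some $c>0$, almost surely $h_\Xi(X_n)=R_0\cdots R_{n-1}\ge e^{cn}$ for all large
$n$.

If $\E[\deg(\rho)]<\infty$, normalise $\Q$ to be a probability measure. The shift
is then ergodic \cite[Section 4]{AL}. We cannot have $R_0=1$ almost surely, since
$\nu_v$ would then be independent of $v$, and hence a point mass by L\'evy's 0-1
law. By \eqref{eq:ratio} and Jensen's inequality, $\log R_0$ has mean in
$(0,\infty]$. The ergodic theorem gives the claim.

Suppose that $\E[\deg(\rho)]=\infty$. By Lemma \ref{lem:overlap},
\[
\Q(R_0\le9)=\E\sum_{v\sim\rho}\nu_v\big(d\nu_v/d\nu_\rho\le9\big)
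\le9\,\E\sum_{v\sim\rho}|\nu_v\wedge\nu_\rho|<\infty.
\]
By Birkhoff's theorem for $\sigma$-finite measures, the frequency of the times
with $R_n\le9$ converges to a shift invariant, $\Q$-integrable limit $Z$. The
function $\phi(v)=E_v[Z]$ is canonical, bounded and harmonic, and
$\E[\deg(\rho)\phi(\rho)]<\infty$. Harmonicity and mass transport give
\[
\E\sum_{v\sim\rho}(\phi(v)-\phi(\rho))^2
=\E\sum_{v\sim\rho}\phi(v)^2-\E[\deg(\rho)\phi(\rho)^2]=0.
\]
By ergodicity $\phi$ is a deterministic constant, which must be zero because the
expected degree is infinite. So the times with $R_n>9$ have density one. By
\eqref{eq:ratio}, the product $\prod_{k<n}\max\{1,1/R_k\}$ has mean at most
$2^n$, and is therefore eventually at most $3^n$. The claim follows for any
$c<\log3$.

Write $p_n(v)=P_\rho(X_n=v)$. Harmonicity gives $p_n(v)h_\Xi(v)\le1$, so
$p_n(X_n)\le e^{-cn}$ for all large $n$. At most $e^{cn/2}$ discs have radius at
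least $e^{-cn/4}$, and so, as in \cite[Lemma 5.1]{AHNR},
\[
P_\rho\big(r(X_n)\ge e^{-cn/4},\ p_n(X_n)\le e^{-cn}\big)\le e^{-cn/2}.
\]
By Borel--Cantelli the radii decay exponentially. The bound on the speed follows
from $1-|z_h(X_n)|\le2\sum_{k\ge n}r(X_k)$ and $d_{hyp}(0,w)\ge-\log(1-|w|)$.
\end{proof}

\section{Open Problems}\label{sec:problems}

\begin{problem}
Theorem \ref{thm:speed} concerns lower limits only. For which unimodular
hyperbolic triangulations do the two limits exist and agree, as they do under a
second moment assumption \cite[Theorem 1.4]{AHNR}?
\end{problem}

\begin{problem}
When \eqref{eq:tail} fails, can a fibre of $\pi$ contain more than two minimal
points?
\end{problem}

{\small
\begin{thebibliography}{99}

\bibitem{AL} D.~Aldous and R.~Lyons. Processes on unimodular random networks.
\emph{Electron. J. Probab.} 12 (2007).

\bibitem{Anc} A.~Ancona. Negatively curved manifolds, elliptic operators, and
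the Martin boundary. \emph{Ann. of Math.} 125 (1987).

\bibitem{ABGN} O.~Angel, M.~T.~Barlow, O.~Gurel-Gurevich and A.~Nachmias.
Boundaries of planar graphs, via circle packings. \emph{Ann. Probab.} 44 (2016).

\bibitem{AHNR} O.~Angel, T.~Hutchcroft, A.~Nachmias and G.~Ray. Unimodular
hyperbolic triangulations: circle packing and random walk. \emph{Invent. Math.}
206 (2016). arXiv:1501.04677.

\bibitem{BLS} I.~Benjamini, R.~Lyons and O.~Schramm. Percolation perturbations
in potential theory and random walks. In \emph{Random Walks and Discrete
Potential Theory}, Cambridge University Press, 1999.

\bibitem{BS} I.~Benjamini and O.~Schramm. Harmonic functions on planar and almost
planar graphs and manifolds, via circle packings. \emph{Invent. Math.} 126 (1996).

\bibitem{Bon} F.~Bonahon. The geometry of Teichm\"uller space via geodesic
currents. \emph{Invent. Math.} 92 (1988).

\bibitem{BH} M.~R.~Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive
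Curvature}. Springer, 1999.

\bibitem{DGGP} M.~Dussaule, I.~Gekhtman, V.~Gerasimov and L.~Potyagailo. The
Martin boundary of relatively hyperbolic groups with virtually abelian parabolic
subgroups. \emph{Enseign. Math.} 66 (2020).

\bibitem{Gou} S.~Gou\"ezel. Local limit theorem for symmetric random walks in
Gromov-hyperbolic groups. \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem{HS} Z.-X.~He and O.~Schramm. Hyperbolic and parabolic packings.
\emph{Discrete Comput. Geom.} 14 (1995).

\bibitem{HP} T.~Hutchcroft and Y.~Peres. Boundaries of planar graphs: a unified
approach. \emph{Electron. J. Probab.} 22 (2017). arXiv:1508.03923.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}.
Cambridge University Press, 2016.

\bibitem{MGT} D.~Mart\'{\i}nez-Granado and D.~P.~Thurston. Lengths as
intersections on surfaces. arXiv:2605.04031 (2026).

\bibitem{Sch} O.~Schramm. Rigidity of infinite (circle) packings.
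\emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem{Woe} W.~Woess. \emph{Random Walks on Infinite Graphs and Groups}.
Cambridge University Press, 2000.

\end{thebibliography}
}

\end{document}
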